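\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\F{{\mathcal F}}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Finite orbits of rational maps]{Polynomial bounds for finite orbits of rational maps over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

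\begin{abstract}
Let $f$ be an arbitrary rational self-map of $\P^N$ of degree at most $d$. We prove that a finite orbit of $f$ which lies in a number field of degree $D$, and whose points have logarithmic height at most $H\geq1$, has at most
\[
(2dDH)^{\kappa}
\]
elements, where $\kappa$ depends only on $N$. The same bound holds for the number of isolated periodic points with such orbits. No polarization, hyperbolicity or good reduction is assumed. We also prove a polynomial bound for finite orbits of abelian groups of birational maps, and a quasi-polynomial bound for arbitrary groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $D$, and $f\colon\P^N\dashrightarrow\P^N$ a rational map of degree $d$. How large can a finite orbit of $f$ in $\P^N(K)$ be? For morphisms with $d\geq2$, Morton and Silverman \cite{MS94} conjecture a bound in terms of $N,d,D$ alone. Their conjecture contains the uniform boundedness of torsion on abelian varieties. For abelian varieties there is an unconditional substitute, which suffices for many applications. By work going back to Masser \cite{Mas} and David \cite{Dav}, the order of a torsion point is at most \emph{polynomial} in $D$ and in the height of the variety. The problem studied here is whether there is such a polynomial bound for algebraic dynamical systems in general. Northcott's theorem only gives a bound which is exponential in the logarithmic height.

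Two approaches have been used for special classes of maps. The first relies on canonical heights. Baker \cite{Bak} showed that a fixed rational function of degree at least two on $\P^1$ has $O(D\log 2D)$ preperiodic points in a field of degree $D$, and Benedetto \cite{Ben} bounded the preperiodic points of a polynomial in terms of its bad places. Looper \cite{Loo} extended Baker's Green function estimate to polarized endomorphisms. Yap \cite{Yap} and Yap--Dinh \cite{YD} bounded from below the degrees of fields generated by periodic points of a fixed polarized endomorphism. The second approach is reduction modulo a prime \cite{MS94,Fak,Hut,Wha}. It bounds periods in terms of the size of a residue field, which can be exponential in $D$, and it needs the orbit to avoid the indeterminacy locus modulo that prime.

Neither approach applies to a general rational map. Even for an automorphism of $\A^3$, the isolated periodic points can have unbounded height, as Matsuzawa and Sano \cite{MaS} recently showed. In this paper we prove the polynomial bound for all rational maps, with the height measured on the orbit itself.

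We begin with the terminology.

\begin{definition}[Maps and orbits]
A \emph{map of degree at most $d$} on $\P^N$ is a tuple $f=(F_0,\dots,F_N)$ of complex forms in $N+1$ variables, having a common degree between $1$ and $d$. It is \emph{defined at} $x$ if some $F_i(x)$ is non-zero. We do not require $f$ to be dominant, or the $F_i$ to be coprime. A \emph{finite orbit} is a finite set $\{x,f(x),f^2(x),\dots\}$ at every point of which $f$ is defined. It is a \emph{cycle} if $f$ permutes it.
\end{definition}

\begin{definition}[Periodic points of bounded height]
Let $h$ be the absolute logarithmic Weil height on $\P^N$. The \emph{mean height} of a finite set is the average of $h$ on it. We write $\Per(f,K,H)$ for the union of the cycles of $f$ which lie in $\P^N(K)$ and have mean height at most $H$. A point of exact period $n$ is \emph{isolated} if it is isolated among the fixed points of $f^n$.
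\end{definition}

In the next three theorems, $K\subset\C$ is a number field of degree $D$, $H\geq1$ is a real number, and $\kappa$ is a constant depending only on $N$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f$ be a map of degree at most $d$ on $\P^N$, and $O\subset\P^N(K)$ a finite orbit of $f$. Assume that either
\begin{itemize}
\item every point of $O$ has height at most $H$; or
\item $O$ is a cycle of mean height at most $H$.
\end{itemize}
Then $|O|\leq(2dDH)^{\kappa}$.
\end{theorem}

We can also control all the cycles at once.

\begin{theorem}\label{thm:count}
Let $f$ be a map of degree at most $d$ on $\P^N$. There are subvarieties $W_1,\dots,W_s\subset\P^N$ and positive integers $n_1,\dots,n_s$ such that
\begin{itemize}
\item $\sum_i\deg W_i\leq(2dDH)^{\kappa}$ and $n_i\leq(2dDH)^{\kappa}$ for all $i$;
\item $f^{n_i}$ restricts to the identity on $W_i$, as a rational map;
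\item each point of $\Per(f,K,H)$ of exact period $n$ lies on some $W_i$ with $n_i=n$.
\end{itemize}
In particular, $\Per(f,K,H)$ contains at most $(2dDH)^{\kappa}$ isolated periodic points.
\end{theorem}

The third theorem applies, for instance, to finite orbits of groups of birational maps. The number of generators does not enter the bounds.

\begin{theorem}\label{thm:group}
Let $S\subset\P^N(K)$ be a finite set of points of height at most $H$. Let $\F$ be a set of maps of degree at most $d$, each of which is defined on $S$ and permutes $S$. Suppose that the permutation group $G$ they generate is transitive.
\begin{enumerate}
\item If $G$ is abelian, then $|S|\leq(2dDH)^{\kappa}$.
\item In general, $|S|\leq(2dDH)^{\kappa\log(2dDH)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} is a lower bound for Galois orbits. If $f$ is defined over $\Q$, and $x$ is an algebraic point of exact period $n$ whose cycle has mean height at most $H$, then $[\Q(x):\Q]\geq n^{1/\kappa}/(2dH)$.
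\end{remark}

\begin{remark}\label{rem:variety}
The results are not limited to projective space. Let $f$ be a rational self-map of a quasi-projective variety $X\subset\P^N$. Finitely many tuples of forms, which we may take of one degree $d$, represent $f$ on its whole domain of definition. Given a finite subset of this domain, a general linear combination of these tuples is defined on it and agrees with $f$ there. So Theorem \ref{thm:main} applies to all finite orbits of $f$, with one and the same $d$.
\end{remark}

\begin{remark}
Silverman \cite{Sil} asked whether an automorphism of $\A^N$ has only finitely many isolated periodic points over a number field; see \cite[Section 1]{MaS}. Theorem \ref{thm:count} shows that there are $O(H^{\kappa})$ of them in cycles of mean height at most $H$. We do not prove finiteness, nor do we remove $H$ from Theorem \ref{thm:main}, which would give the Morton--Silverman conjecture. We make no attempt to optimize $\kappa$, and the results quoted above are sharper in the cases they cover.
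\end{remark}

The proof has two parts. The first compares the height of a point $(x,f^j(x))$ with the degree of a graph on which it lies. On a variety whose degree exceeds a power of $DH$, the $K$-points of height at most $H$ lie in a proper closed subset of controlled degree. The degree of the graph of $f^j$ over a subvariety $W$ increases by a factor at most $d^N$ at each step. So, if it ever becomes large, we can apply this fact at the first such $j$ and lower the dimension of $W$ at polynomial cost. We are left with subvarieties over which \emph{all} iterates have small degree (Proposition \ref{prop:slow}).

This remaining case includes translations on abelian varieties, where the dynamics gives no degree growth at all. In the second part we create some. If a cycle $(x_a)_a$ is too long, the rule $(x_a,x_b)\mapsto x_{a+b}$ is interpolated by a rational map of small degree. This map is the group law of an algebraic group with torsion. Multiplication by two on that group preserves the cycle, up to translation, and its iterates have exponentially growing degrees. The first part then gives a contradiction (Proposition \ref{prop:torsor}).

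The fact used in the first part belongs to the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. For $K=\Q$ it follows from a theorem of Binyamini and Novikov \cite{BN}. We need polynomial dependence on $D$, and we derive it from their parametrization theorem. Raising degrees in order to run the determinant method repeatedly is an idea of Ellenberg, Lawrence and Venkatesh \cite{ELV}, who use \'etale covers for this purpose. Point counting was used to bound Galois orbits of torsion and special points by Schmidt \cite{Sch} and Binyamini--Schmidt--Yafaev \cite{BSY}, through transcendental uniformizations. Our interpolation of the group law is modelled on the Berlekamp--Welch argument, as used in low degree testing \cite{PS}.

\medskip
\noindent{\bf Convention.}
\begin{itemize}
\item In Section \ref{sec:proof}, varieties are irreducible, closed in a projective space, and defined over $\C$. For $Z\subset\P^n$ we put $Z(K)=Z\cap\P^n(K)$. Implied constants depend only on the dimension of the ambient space.
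\item The degree of a closed set is the sum of the degrees of its irreducible components. We use B\'ezout's inequality $\deg(Y\cap Y')\leq\deg Y\cdot\deg Y'$ freely \cite[Section 12.3]{Ful}. If $Z$ is a variety of dimension $e$, and $\varphi$ is given by forms of degree $k\geq1$ not all vanishing on $Z$, then $\deg\overline{\varphi(Z)}\leq k^e\deg Z$.
\item A variety $Z$ is cut out, as a set, by forms of degree $\deg Z$. Hence a closed subset $Y\subsetneq W$ of a variety $W$ lies in the zero set of a form of degree at most $\deg Y$ which does not vanish identically on $W$.
\item Products of projective spaces carry the Segre embedding. Thus $h(x,y)=h(x)+h(y)$. For a rational map $g\colon W\dashrightarrow\P^N$, the closure of its graph is denoted by $\G(g|W)\subset\P^N\times\P^N$.
\end{itemize}

\section{Degrees of graphs and proof of the main theorem}\label{sec:proof}

In this section we prove Theorems \ref{thm:main}, \ref{thm:count} and \ref{thm:group}. Throughout, $K\subset\C$ is a number field of degree $D$, and $H\geq1$. All the arithmetic in the proofs is contained in the following statement.

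\begin{proposition}\label{prop:det}
For every $n\geq1$ there is $c_0\geq1$ with the following property. Let $Z\subset\P^n$ be a variety of positive dimension and of degree $t\geq(2DH)^{c_0}$. Then the points of $Z(K)$ of height at most $H$ lie in a closed subset $Y\subsetneq Z$ with $\deg Y\leq t^{c_0}$.
\end{proposition}

We use the polynomial form of the Yomdin--Gromov lemma.

\begin{theorem}[{\cite[Theorem 1]{BN}}]\label{thm:BN}
Let $X\subset[0,1]^m$ be a semialgebraic set of dimension $\mu$, defined by conditions $p_j=0$ or $p_j<0$ with $\sum_j\deg p_j=\beta$. Let $r\geq1$. Then $X$ is covered by the images of at most $P_m(\beta)r^{\mu}$ maps $\phi\colon(0,1)^{\mu}\to X$ of class $C^r$ such that $\|\partial^{\alpha}\phi\|_{\infty}\leq\alpha!$ for $|\alpha|\leq r$. Here $P_m$ is a polynomial depending only on $m$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $e=\dim Z$. Since $t\geq2$, we have $e<n$. A general linear projection maps $Z$ finitely and birationally onto a hypersurface of degree $t$ in $\P^{e+1}$, and it is an isomorphism over the smooth locus of this hypersurface. A partial derivative of the equation therefore gives a form of degree $t-1$ which vanishes on the singular locus of $Z$ but not on $Z$. So we only need to treat smooth points.

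Let $m_1,\dots,m_M$ be monomials forming a basis of the degree $t$ part of the homogeneous coordinate ring of $Z$. The same projection gives the lower bound in
\begin{equation}\label{eq:hilbert}
\frac{t^{e+1}}{(e+1)!}\leq\binom{t+e+1}{e+1}-1\leq M\leq(t+1)^n.
\end{equation}
Set $r=\lfloor(M/2)^{1/e}\rfloor\geq1$.

By symmetry in the coordinates, it suffices to consider points $(1:x_1:\dots:x_n)$ with $|x_i|\leq1$ for all $i$. Apply Theorem \ref{thm:BN}, after rescaling, to the part of the affine chart of $Z$ on which the real and imaginary parts of all $x_i$ lie in $(-2,2)$. If non-empty, this set has real dimension $2e$, and we can take $\beta=t^{O(1)}$. We obtain $t^{O(1)}$ maps $\phi\colon(0,1)^{2e}\to Z$ whose complex coordinates satisfy $|\partial^{\alpha}\phi_i|\leq8\,\alpha!$ for $|\alpha|\leq r$. Divide each cube into $4^{2e}$ cubes of side $1/4$.

We claim that, in the image of one small cube, the points under consideration lie on a hypersurface of degree $t$ not containing $Z$. The proposition follows from this. Suppose that the claim fails. Then there are $M$ such points $P_j=\phi(u_j)$, with the $u_j$ in one small cube, for which
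\[
\Theta=\det\bigl(m_i(P_j)\bigr)_{1\leq i,j\leq M}\neq0.
\]
At each place $v$ of $K$, we have $\log|\Theta|_v\leq t\sum_j\log\max_i|x_i(P_j)|_v$, with $M\log M$ added if $v$ is archimedean. These upper bounds are non-negative because $x_0=1$. By the product formula,
\begin{equation}\label{eq:lower}
\log|\Theta|\geq-DM(tH+\log M).
\end{equation}

Now we bound $\Theta$ from above. Each $m_i\circ\phi$ is a product of $t$ coordinate functions, counting $x_0=1$. By the Leibniz rule,
\[
\sum_{|\alpha|=r}\frac{|\partial^{\alpha}(m_i\circ\phi)|}{\alpha!}\leq8^t\binom{2et+r-1}{r}\leq2^{(2e+3)t+r}.
\]
Near $P_1$, the variety $Z$ is a complex manifold of dimension $e$. Vanishing to order at least $r$ at $P_1$ therefore imposes at most $r^e\leq M/2$ linear conditions on a combination $g=\sum_i\gamma_im_i$. Choose a unitary matrix with $\lceil M/2\rceil$ rows $(\gamma_i)$ satisfying these conditions. For such a row, the derivatives of $g\circ\phi$ of order less than $r$ vanish at $u_1$. Taylor's formula gives
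\[
|g(P_j)|\leq\sqrt M\,2^{(2e+3)t+r}4^{-r}=\sqrt M\,2^{(2e+3)t-r}.
\]
For the other rows we have $|g(P_j)|\leq\sqrt M$. Multiplication by a unitary matrix does not change $|\Theta|$, so Hadamard's inequality yields
\begin{equation}\label{eq:upper}
\log|\Theta|\leq M\Bigl(\log M+(2e+3)t\log2-\frac r2\log2\Bigr).
\end{equation}
Since $\log M=O(t)$, the bounds \eqref{eq:lower} and \eqref{eq:upper} give $r=O(tDH)$. By \eqref{eq:hilbert} and the definition of $r$, this implies $t=O((DH)^e)$. That is impossible if $c_0$ is large enough.
\end{proof}

We apply this to graphs. A composition of maps is said to be defined at a point if each factor is defined at the corresponding image of the point.

\begin{lemma}\label{lem:stop}
There is $c=c(N)\geq1$ with the following property. Let $W\subset\P^N$ be a variety of positive dimension. Let $f_1,\dots,f_n$ be maps of degree at most $d$, and set $g_j=f_j\circ\dots\circ f_1$. Assume that $g_n$ is defined at some point of $W$, and that
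\[
\deg\G(g_n|W)>R\geq\max\{2^N\deg W,\ d,\ (2DH)^c\}.
\]
Then there are $j\in\{1,\dots,n\}$ and a closed subset $Y\subsetneq W$ with $\deg Y\leq R^c$ which contains every $x\in W$ such that $g_n$ is defined at $x$ and both $x$ and $g_j(x)$ are $K$-points of height at most $H$.
\end{lemma}

\begin{proof}
Put $g_0=\id$ and $\G_j=\G(g_j|W)$. Then $\deg\G_0=2^{\dim W}\deg W\leq R$, and $\G_j$ is the closure of the image of $\G_{j-1}$ under $\id\times f_j$. Write $f_j=(F_0,\dots,F_N)$, with forms of degree $k\leq d$, and choose a coordinate $x_l$ not vanishing on $W$. Then $\id\times f_j$ is given by the products $x_l^{k-1}x_iF_{i'}(y)$, which are forms of degree $k$ in the Segre coordinates. Hence $\deg\G_j\leq d^N\deg\G_{j-1}$.

Let $j$ be the first index with $\deg\G_j>R$. Then $\deg\G_j\leq R^{N+1}$. The points $(x,g_j(x))$ in question lie in $\G_j(K)$ and have height at most $2H$. If $c$ is large, Proposition \ref{prop:det} puts them in a proper closed subset of $\G_j$ of degree at most $R^c$. Let $Y$ be its first projection.
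\end{proof}

Next we choose the subvariety to which Lemma \ref{lem:stop} will be applied.

\begin{definition}
Let $T\subset\P^N$ be a non-empty finite set and $C\geq1$. A \emph{$C$-carrier} of $T$ is a pair $(W,\delta)$, where $W\subset\P^N$ is a variety and $\delta\geq2$ is a real number, such that
\begin{enumerate}
\item[(a)] $\deg W\leq\delta$ and $|T\cap W|\geq|T|/\delta$;
\item[(b)] every closed subset of $\P^N$ of dimension less than $\dim W$ and degree at most $\delta^C$ contains fewer than $\delta^{-C}|T|$ points of $T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:carrier}
For every $B\geq2$, the set $T$ has a $C$-carrier $(W,\delta)$ with $B\leq\delta\leq B^{(2C)^N}$. If $\dim W=0$, then $|T|\leq\delta$.
\end{lemma}

\begin{proof}
The pair $(\P^N,B)$ satisfies (a). Suppose that $(W,\delta)$ satisfies (a), and a closed set $Y$ violates (b). Since $Y$ has at most $\delta^C$ components, one of them, say $W'$, contains at least $\delta^{-2C}|T|$ points of $T$. Then $(W',\delta^{2C})$ satisfies (a), and $\dim W'<\dim W$. This can happen at most $N$ times. The last assertion follows from (a).
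\end{proof}

\begin{definition}
Let $\F$ be a set of maps of degree at most $d$. A \emph{word} is a finite composition of elements of $\F$, the identity included. A non-empty finite set $T\subset\P^N(K)$ is \emph{$H$-bounded} if every word $w$ is defined at every point of $T$, and satisfies
\[
w(T)\subset\P^N(K)\quad\text{and}\quad\sum_{x\in T}h(w(x))\leq H|T|.
\]
\end{definition}

\begin{proposition}\label{prop:slow}
There is $c_1=c_1(N)\geq3$ with the following property. Let $T$ be $H$-bounded. Let $C\geq c_1$, and let $(W,\delta)$ be a $C$-carrier of $T$ with $\delta\geq2dDH$ and $\dim W\geq1$. Then
\[
\deg\G(w|W)\leq\delta^{c_1}
\]
for every word $w$.
\end{proposition}

\begin{proof}
Put $H'=4\delta H$, so that $2DH'\leq\delta^4$. Let $k=\max\{N+1,4c\}$, $R=\delta^k$ and $c_1=kc$. Suppose that $\deg\G(w|W)>R$. Lemma \ref{lem:stop}, applied with $H'$ in place of $H$, gives a word $g_j$ and a closed set $Y\subsetneq W$ of degree at most $\delta^{c_1}$. At most $|T|/(4\delta)$ points $x\in T$ have $h(x)>H'$, and at most $|T|/(4\delta)$ have $h(g_j(x))>H'$. So $Y$ contains at least $|T|/(2\delta)$ points of $T$, which contradicts (b).
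\end{proof}

As a consequence, permutations of $T$ give birational maps of $W$.

\begin{lemma}\label{lem:action}
In the situation of Proposition \ref{prop:slow}, assume $C\geq2c_1$. Let $G$ be a transitive group of permutations of $T$, each induced by a word. Put $T_W=T\cap W$. Let $G_0\subset G$ be the stabilizer of the set $T_W$, and $G_1$ the group of permutations of $T_W$ induced by $G_0$. Then:
\begin{enumerate}
\item $[G:G_0]\leq2\delta$;
\item restricting words to $W$ defines an injective homomorphism $G_1\to\Bir(W)$;
\item a non-trivial element of $G_1$ fixes fewer than $\delta^{-C}|T|$ points of $T_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\in G$ be induced by a word $w$, and put $W'=\overline{w(W)}$. Then $\dim W'\leq\dim W$ and $\deg W'\leq\delta^{c_1}$. Suppose that $|\gamma T_W\cap T_W|\geq\delta^{-C}|T|$; this holds in particular for $\gamma\in G_0$. Applying (b) to $W\cap W'$, we get $W'=W$. So $w$ restricts to a dominant self-map of $W$, and $\gamma\in G_0$.

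Put $\sigma=|T_W|/|T|\geq1/\delta$. By transitivity, the average of $|\gamma T_W\cap T_W|$ over $G$ is $\sigma^2|T|$. Therefore
\[
\sigma^2\leq\frac{\sigma}{[G:G_0]}+\delta^{-C}\leq\frac{\sigma}{[G:G_0]}+\frac{\sigma^2}{2},
\]
which proves (1).

If two words have different restrictions to $W$, their graphs meet in a set of dimension less than $\dim W$ and degree at most $\delta^{2c_1}$. By (b), the two words agree at fewer than $\delta^{-C}|T|$ points of $T_W$. So the self-map of $W$ attached above to $\gamma\in G_0$ depends only on the image of $\gamma$ in $G_1$. This assignment respects composition and the identity, so it takes values in $\Bir(W)$. It is injective because words are defined at all points of $T_W$. This proves (2). Comparing a word with the identity proves (3).
\end{proof}

We shall need formulas for these maps.

\begin{lemma}\label{lem:formula}
Let $W\subset\P^N$ be a variety, $g\colon W\dashrightarrow\P^N$ a rational map, and $k\geq\deg\G(g|W)$ an integer. Then $g$ is represented by a tuple of forms of degree $N(N+1)k$.
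\end{lemma}

\begin{proof}
We follow Kronecker's classical construction. Put $e=\dim W$ and $\G=\G(g|W)$. We may assume that the coordinates $x_0$ and $y_0$ on the two factors do not vanish identically on $\G$. Let $z_0,\dots,z_e$ be general linear combinations of the $x_i/x_0$. Then $z=(z_1,\dots,z_e)$ is a transcendence basis of $\C(W)$, and $z_0$ generates $\C(W)$ over $\C(z)$. For $u=(y_i/y_0)\circ g$, consider
\[
\prod_{\sigma}\bigl(U-\sigma(z_0)-\lambda\sigma(u)\bigr)\in\C(z)[\lambda,U],
\]
where $\sigma$ runs over the embeddings of $\C(W)$ into an algebraic closure of $\C(z)$. This polynomial is monic in $U$, and at $\lambda=0$ it is the minimal polynomial of $z_0$. So it is irreducible. Multiplying by the least common denominator gives an irreducible polynomial $\Psi\in\C[z,\lambda,U]$.

The zero set of $\Psi$ is the closure of the image of $\G\times\P^1$ under $(z,\lambda,z_0+\lambda u)$. This map is a linear projection in the Segre embedding, where $\G\times\P^1$ has degree $(e+1)\deg\G$. Hence $\deg\Psi\leq(N+1)k$. Differentiating the identity $\Psi(z,\lambda,z_0+\lambda u)=0$ at $\lambda=0$, we find
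\[
u=-\frac{\Psi_{\lambda}(z,0,z_0)}{\Psi_U(z,0,z_0)}.
\]
The denominator is non-zero by separability. It remains to put the $N$ functions $u$ over a common denominator and homogenize.
\end{proof}

The next proposition treats the case in which the dynamics provides no degree growth. It is the main step of the proof.

\begin{proposition}\label{prop:torsor}
There is $c_2=c_2(N)$ with the following property. Let
\begin{itemize}
\item $t\geq2DH$ be an integer, and $W\subset\P^N$ a variety of positive dimension with $\deg W\leq t$;
\item $A\subset\Bir(W)$ be a finite abelian group, written additively, such that each $a\in A$ is represented by a tuple $F_a$ of forms of degree $t$;
\item $(x_a)_{a\in A}$ be points of $W(K)$ such that $\sum_ah(x_a)\leq H|A|$ and $(x_b,x_{a+b})\in\G(a|W)$ for all $a,b\in A$.
\end{itemize}
Then some form of degree at most $t^{c_2}$, not identically zero on $W$, vanishes at $x_a$ for more than $t^{-c_2}|A|$ values of $a$.
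\end{proposition}

\begin{proof}
Put $\Delta=t^{c_2}$, and suppose that there is no such form. The exponents $O(1)$ below do not depend on $c_2$, which is chosen larger than all of them. By induction on $k$, our assumption implies:
\begin{itemize}
\item[$(*)$] a multihomogeneous form on $(\P^N)^k$, of degree at most $\Delta$ in each factor, which vanishes at all points $(x_{a_1},\dots,x_{a_k})$, vanishes on $W^k$.
\end{itemize}
Also $|A|\geq\Delta>1$, since some linear form vanishes at $x_0$ but not on $W$.

Fix coordinate vectors for the points $x_a$, and denote them by the same letters. For vectors $u,v$, let $u\wedge v$ be the collection of their $2\times2$ minors. By hypothesis,
\begin{equation}\label{eq:shift}
F_a(x_b)\in\C x_{a+b}\quad\text{and}\quad F_b(x_a)\in\C x_{a+b}\qquad(a,b\in A).
\end{equation}

\begin{claim}\label{claim:mu}
There is a tuple $\mu(x,y)$ of $N+1$ forms of bidegree $(t^{O(1)},t)$, not identically zero on $W\times W$, such that for each $a\in A$ the tuple $\mu(x_a,\cdot)$ either vanishes on $W$ or represents $a$.
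\end{claim}

We postpone the proof of the claim, and first show that $\mu$ is a group law. The claim gives $\mu(x_a,x_b)\in\C x_{a+b}$ for all $a,b$. Applying $(*)$ to $E(\mu(x,y))$, for the equations $E$ of $W$ of degree $\deg W$, we see that $\mu$ defines a rational map $W\times W\dashrightarrow W$. In the same way, the identities
\begin{align}
\mu(x,y)\wedge\mu(y,x)&=0,\label{eq:comm}\\
\mu(\mu(x,y),z)\wedge\mu(x,\mu(y,z))&=0,\label{eq:assoc}\\
F_b(\mu(x,y))\wedge\mu(F_b(x),y)&=0\qquad(b\in A)\label{eq:equiv}
\end{align}
hold for $x,y,z\in W$, since they hold when $x,y,z$ are among the $x_a$.

By $(*)$, there is some $a$ for which $\mu(x_a,\cdot)$ represents the birational map $a$. For general $y$, the point $(x_a,y)$ is then isolated in its fibre under $(x,y)\mapsto(x,\mu(x,y))$. So this map is dominant, of some finite degree $q$. Thus $\mu(x,\cdot)$ has degree $q$ for general $x$. By \eqref{eq:assoc}, we have $\mu(\mu(x,y),\cdot)=\mu(x,\cdot)\circ\mu(y,\cdot)$ for general $(x,y)$. Hence $q=q^2$, that is, $q=1$. By \eqref{eq:comm}, the map $(x,y)\mapsto(\mu(x,y),y)$ is birational as well.

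Weil's theorem \cite{Wei} (see also \cite[Section 5.1]{BLR}) states that an associative rational law of composition for which these two maps are birational comes from an algebraic group. That is, there are a connected algebraic group $J$ and a birational map $\iota\colon W\dashrightarrow J$ carrying $\mu$ to the group law. By \eqref{eq:comm}, $J$ is commutative. By \eqref{eq:equiv}, each $b\in A$ becomes the translation by a point $\tau_b\in J$. As $A\neq0$, the group $J$ has non-trivial torsion. Hence $J(\C)=\C^{\dim W}/\Lambda$ with $\Lambda$ discrete and non-zero, and multiplication by two on $J$ has degree $2^{\operatorname{rank}\Lambda}\geq2$.

For $b\in A$, consider the tuple
\[
\psi_b(x)=\mu(x,F_b(x)),
\]
which has degree $d'=t^{O(1)}$. If $\psi_b$ is defined at $x_a$, it sends $x_a$ to $x_{2a+b}$. If $\psi_b$ is not identically zero on $W$, then $\iota$ conjugates $\psi_b|W$ to $x\mapsto2x+\tau_b$. Indeed, the latter map is dominant, so the two expressions $\mu(x,y)$ and $\iota^{-1}(\iota(x)+\iota(y))$ of the same rational map are both defined at $(x,b(x))$ for general $x$.

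Choose $(a,b)\in A^2$ uniformly at random. Each of the following events has probability at most $1/\Delta$:
\begin{itemize}
\item $F_b(x_a)=0$;
\item $\mu(x_a,\cdot)$ vanishes on $W$;
\item $\mu(x_a,\cdot)$ does not vanish on $W$, but $\mu(x_a,x_{a+b})=0$.
\end{itemize}
So $\psi_b$ is defined at $x_a$ with probability at least $1-3/\Delta$.

For an integer $k\geq1$, put
\[
R=t^k,\qquad n=\lfloor\log_2R\rfloor+1,\qquad H'=4(n+1)H.
\]
Then $n+1\leq3kt$ and $2DH'\leq12kt^2$. Since $t\geq2$, we can fix $k$, depending only on $N$, so that $R\geq\max\{2^Nt,d',(2DH')^c\}$.

Now choose $a_0,b_1,\dots,b_n\in A$ independently and uniformly, and put $a_j=2a_{j-1}+b_j$. Each $a_j$ is uniform in $A$, and each pair $(a_{j-1},b_j)$ is uniform in $A^2$. Consider the event that $\psi_{b_j}$ is defined at $x_{a_{j-1}}$ for $1\leq j\leq n$, and $h(x_{a_j})\leq H'$ for $0\leq j\leq n$. Its probability is at least
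\[
1-\frac{3n}{\Delta}-\frac{(n+1)H}{H'}\geq\frac12.
\]
Fix $b_1,\dots,b_n$ so that it occurs for at least half of the values of $a_0$. The map $g=\psi_{b_n}\circ\dots\circ\psi_{b_1}$ is then a dominant self-map of $W$ of topological degree at least $2^n$. Hence $\deg\G(g|W)\geq2^n>R$. By Lemma \ref{lem:stop}, there is a closed set $Y\subsetneq W$ of degree at most $R^c=t^{O(1)}$ which contains $x_a$ for at least half of all $a\in A$. A form of degree at most $\deg Y$ vanishing on $Y$ but not on $W$ contradicts our assumption.

\begin{proof}[Proof of Claim \ref{claim:mu}]
Let $V_i$ be the degree $i$ part of the homogeneous coordinate ring of $W$, so that $\dim V_i\leq(i+1)^N$. By $(*)$, there is a subset $A_0\subset A$ with $|A_0|=\dim V_{2t}$ such that no non-zero element of $V_{2t}$ vanishes at all $x_b$, $b\in A_0$. Consider the linear system
\begin{equation}\label{eq:system}
\Phi(x_b)\wedge F_b(x)=0\qquad(b\in A_0)
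\end{equation}
in the unknown $\Phi\in V_t^{N+1}$, with $x\in W$ as a parameter. It has $s=(N+1)\dim V_t$ unknowns, and its coefficients are forms of degree $t$ in $x$.

For $x=x_a$, the system has the non-zero solution $\Phi=F_a$, by \eqref{eq:shift}. So all its $s\times s$ minors vanish at every $x_a$. They have degree $st=t^{O(1)}$, so by $(*)$ they vanish on $W$. Thus the system has rank $\rho<s$ over $\C(W)$. Cramer's rule gives a solution $\mu_0(x,\cdot)$, not identically zero for $x\in W$, whose coordinates are forms of degree $\rho t$ in $x$.

For each $b\in A_0$, choose a component of $F_b$ which is not identically zero on $W$, and let $Q$ be the product of these forms. Put $\mu(x,y)=Q(x)\mu_0(x,y)$. If $Q(x_a)=0$, then $\mu(x_a,\cdot)=0$. Otherwise $F_b(x_a)$ is a non-zero multiple of $x_{a+b}$ for every $b\in A_0$, and \eqref{eq:system} gives $\mu_0(x_a,x_b)\in\C x_{a+b}$. By \eqref{eq:shift}, the forms $\mu_0(x_a,y)\wedge F_a(y)$, which have degree $2t$, then vanish at $y=x_b$ for all $b\in A_0$. Hence they vanish on $W$, and $\mu(x_a,\cdot)$ is zero on $W$ or represents $a$.
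\end{proof}
This finishes the proof of Proposition \ref{prop:torsor}.
\end{proof}

\begin{proposition}\label{prop:abelian}
There is $\kappa_0=\kappa_0(N)$ with the following property. Let $T$ be $H$-bounded. Suppose that there is a transitive abelian group $G$ of permutations of $T$, each induced by a word. Then $|T|\leq(2dDH)^{\kappa_0}$.
\end{proposition}

\begin{proof}
Let $C$ be large in terms of $N$. Let $(W,\delta)$ be a $C$-carrier of $T$ given by Lemma \ref{lem:carrier} with $B=2dDH$. It suffices to show that $\dim W=0$.

Suppose not, and use the notation of Lemma \ref{lem:action}. A transitive abelian permutation group acts freely. So $A=G_0\simeq G_1$ is a subgroup of $\Bir(W)$ with $|A|\geq|T|/(2\delta)$. Choose $x_0\in T_W$, and let $x_a$ be its image under $a\in A$. These are distinct points of $T$, so their mean height is at most $2\delta H$. We have $(x_b,x_{a+b})\in\G(a|W)$, because a word inducing $a$ is defined at $x_b$.

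By Proposition \ref{prop:slow} and Lemma \ref{lem:formula}, each $a\in A$ is represented by forms of degree $t=N(N+1)\lceil\delta^{c_1}\rceil$. Note that $t\geq\deg W$ and $t\geq2D\cdot2\delta H$. Proposition \ref{prop:torsor} now gives a proper closed subset of $W$, of degree at most $\delta t^{c_2}$, which contains more than $|T|/(2\delta t^{c_2})$ points of $T$. Since $2\delta t^{c_2}=\delta^{O(1)}$, this contradicts (b) for large $C$.
\end{proof}

In the remaining proofs, we write $B=2dDH$ and $P=B^{\kappa_0}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\F=\{f\}$. Under either assumption, $O$ is $H$-bounded. If $O$ is a cycle, Proposition \ref{prop:abelian} gives $|O|\leq P$.

Now suppose that all points of $O$ have height at most $H$. The cycle contained in $O$ has at most $P$ points. Let $C$ be large in terms of $N$, and let $(W,\delta)$ be a $C$-carrier of $O$ given by Lemma \ref{lem:carrier}. We show that $|O|\leq\delta^C$, which proves the theorem. Suppose otherwise. Then $e=\dim W\geq1$.

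Put $T_j=f^j(O\cap W)$ and $W_j=\overline{f^j(W)}$. By Proposition \ref{prop:slow}, $\deg W_j\leq\delta^{c_1}$ for all $j$. The map $f$ is injective on $O$ with one suitable point removed, so $|T_j|\geq|O|/\delta-j$. Let $k=\lceil4\delta\rceil$. Since $|O|>\delta^C$, each of $T_0,\dots,T_{k-1}$ has at least $|O|/(2\delta)$ elements. Their sizes add up to at least $2|O|$. By inclusion and exclusion, there are $i<j<k$ with
\[
|T_i\cap T_j|\geq|O|/k^2\geq\delta^{-C}|O|.
\]
Applying (b) to $W_i\cap W_j$, we find that $W_i=W_j$ and that this variety has dimension $e$. So the sequence $(W_n)_{n\geq i}$ is periodic. Its dimensions do not increase, so $\dim W_n=e$ for all $n$.

Choose $n$ such that $T_n$ is contained in the cycle. Then some point $y$ of the cycle is the image under $f^n$ of at least $|O|/(\delta P)\geq\delta^{-1-\kappa_0}|O|$ points of $O\cap W$. These points lie in the first projection of
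\[
\G(f^n|W)\cap(\P^N\times\{y\}).
\]
This set has degree at most $\delta^{c_1}$. It has dimension less than $e$, because $W_n$ is not a point. This contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Every cycle in $\Per(f,K,H)$ has length at most $P$, so each of its points has height at most $PH$. Fix $n\leq P$, and let $S_n$ be the set of points of $\Per(f,K,H)$ of exact period $n$. Let $W$ be a variety meeting $S_n$ on which $f^n$ is not the identity; in particular $\dim W\geq1$. We claim that $S_n\cap W$ lies in a closed set $Y\subsetneq W$ of degree $(B\deg W)^{O(1)}$.

Put $R=\max\{2^N\deg W,d,(2DPH)^c\}$. If $\deg\G(f^n|W)>R$, the claim follows from Lemma \ref{lem:stop}, applied with $PH$ in place of $H$. Otherwise, let $Y$ be the first projection of the intersection of $\G(f^n|W)$ with the diagonal. Then $Y\neq W$ and $\deg Y\leq2^NR$. This proves the claim.

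Start with $\P^N$. At each stage, discard the varieties which miss $S_n$, keep those on which $f^n$ is the identity, and replace each of the others by the components of the set $Y$ given by the claim. After at most $N$ stages of replacement, $S_n$ is covered by varieties of total degree $B^{O(1)}$ on which $f^n$ is the identity. Collecting these for all $n\leq P$ proves the first assertion. An isolated point of exact period $n$ cannot lie on a positive-dimensional variety on which $f^n$ is the identity. So it is one of the $W_i$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Since $G$ is finite, each of its elements is induced by a word. Every non-empty subset of $S$ is $H$-bounded. So (1) follows from Proposition \ref{prop:abelian}.

For (2), let $C=\max\{2c_1,\kappa_0+2\}$, and let $(W,\delta)$ be a $C$-carrier of $T=S$ given by Lemma \ref{lem:carrier}. We may assume $\dim W\geq1$, and we use the notation of Lemma \ref{lem:action}. Let $A\subset G_1$ be an abelian subgroup. By Proposition \ref{prop:abelian}, each orbit of $A$ in $T_W$ has at most $P$ points. The number of orbits is the average number of fixed points, so Lemma \ref{lem:action}(3) gives
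\[
\frac{|T_W|}{P}\leq\frac{|T_W|}{|A|}+\delta^{-C}|S|\leq\frac{|T_W|}{|A|}+\frac{|T_W|}{2P}.
\]
Thus $|A|\leq2P$.

By a theorem of Pyber \cite{Pyb}, there is an absolute constant $\varepsilon>0$ such that every finite group of order $m$ has an abelian subgroup of order at least $2^{\varepsilon\sqrt{\log m}}$. Hence $\log|G_1|=O((\log B)^2)$. The set $S$ is a union of $[G:G_0]$ translates of one $G_1$-orbit in $T_W$. Therefore $|S|\leq2\delta|G_1|$, and (2) follows.
\end{proof}

\section{Examples}

\begin{example}
The dependence on $D$ and $d$ in Theorem \ref{thm:main} cannot be better than polynomial. If $\zeta$ is a primitive $n$-th root of unity, then $x\mapsto\zeta x$ has a cycle of length $n$ and height zero, in a field of degree at most $n$. By Lagrange interpolation, $\{1,\dots,n\}$ is a cycle of a polynomial over $\Q$ of degree at most $n$, and its points have height at most $\log n$.

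The finiteness of the orbit is also needed. The first $n$ points of the orbit of $1$ under $x\mapsto x+1$ have height at most $\log n$. The corresponding group is the additive group, on which multiplication by two has degree one. This is the case excluded by the torsion argument in Proposition \ref{prop:torsor}.
\end{example}

\begin{example}
Let $\mathcal A\to V$ be an abelian scheme over a smooth quasi-projective variety, both defined over a number field $K_0$. Consider the automorphism
\[
f\colon\mathcal A\times_V\mathcal A\longrightarrow\mathcal A\times_V\mathcal A,\qquad(a,x)\mapsto(a,a+x).
\]
Fix a projective embedding of $\mathcal A\times_V\mathcal A$, and an ample height $h_V\geq1$ on $V$. Let $K\supset K_0$ and $v\in V(K)$, and let $a\in\mathcal A_v(K)$ have order $n$. Then $(a,0)$ has exact period $n$. By the Silverman--Tate comparison of Weil and N\'eron--Tate heights \cite{Sil83}, the points of its cycle have height $O(h_V(v))$. Theorem \ref{thm:main} and Remark \ref{rem:variety} give
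\[
n\leq C\bigl([K:\Q]\,h_V(v)\bigr)^{\kappa},
\]
with $C$ and $\kappa$ depending only on the family. Apart from the value of the exponent, this is the bound of Masser's type mentioned in the introduction.
\end{example}

\begin{example}
Let $X\subset\A^N$ be the $\mathrm{SL}_r$-character variety of a closed orientable surface. The mapping class group acts on $X$, and a finite set of generators acts by polynomial maps of some degree $d$. By Theorem \ref{thm:main}, a cycle of any fixed mapping class, lying in a field of degree $D$ and having mean height at most $H$, has length $O((DH)^{\kappa})$. By Theorem \ref{thm:group}, a finite orbit of the whole group, lying in such a field and having all heights at most $H$, has at most $(2dDH)^{\kappa\log(2dDH)}$ points. No integrality of the characters is required.
\end{example}

In the proof of Theorem \ref{thm:group}(2), the logarithm in the exponent arises only in the last step, where we pass from the abelian subgroups of $G_1$ to $G_1$ itself. That step ignores the action of $G_1$ on $W$.

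\begin{question}
Does the bound $|S|\leq(2dDH)^{\kappa}$ of Theorem \ref{thm:group}\textup{(1)} hold for every transitive group $G$?
\end{question}

\end{document}
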